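\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\APL}{A_{\mathrm{PL}}}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\title[Representing fundamental classes by products]{Representing
  fundamental classes by products:\\ aspherical manifolds\\
  and simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that the fundamental class of a closed aspherical manifold
  can be represented by a product of manifolds if and only if its
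  fundamental group is virtually a product of two infinite groups. We
  also determine the possible dimensions of the factors, and thereby
  compute Gromov's surface semi-norm for all aspherical manifolds. At
  the other extreme, in every dimension at least~$143$ we construct a
  simply connected manifold whose fundamental class cannot be
  represented by a product; this answers a question of Kotschick and
  L\"oh. These manifolds are strongly inflexible, and so finite
  functorial semi-norms need not vanish on simply connected spaces.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
By a theorem of Thom, every rational homology class is a multiple of
the image of the fundamental class of a manifold~\cite{thom}. In his
discussion of functorial semi-norms, Gromov asked what remains of this
when only products are admitted as
domains~\cite[5.34--5.36]{gromov}. Throughout this article,
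manifolds are oriented, closed, and connected, and (co)homology has
rational coefficients unless indicated otherwise.

\begin{defi}\hfil
  \begin{itemize}
  \item The fundamental class of a manifold~$M$ is \emph{represented
      by} a manifold~$S$ of the same dimension if there is a
    map~$S \to M$ of non-zero degree. It is \emph{representable by a
      product} if one can take~$S = S_1 \times S_2$ with both factors
    of positive dimension.
  \item A group is \emph{reducible} if it has a subgroup of finite
    index that is a direct product of two infinite groups.
  \end{itemize}
\end{defi}

L\"oh proved that fundamental classes of negatively curved manifolds
are not representable by products~\cite{loeh}. Kotschick and L\"oh
extended this to all rationally essential manifolds whose fundamental
group is not \emph{presentable by a product}, that is, has no two
commuting infinite subgroups generating a subgroup of finite index;
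this settles the non-positively curved case~\cite{kl} and covers many
other groups~\cite{kl2,hk}. Their criterion gives no information if
the centre is infinite. That case has been resolved for
$3$-manifolds~\cite{kn} and, by Neofytidis, for certain circle
bundles, for aspherical geometric $4$-manifolds, and for the
$5$-dimensional Heisenberg manifold~\cite{neo}. Neofytidis also showed
that, for aspherical manifolds, reducibility of the fundamental group
is sufficient for representability~\cite[Theorem~A]{neo}, and asked
how close it is to being necessary. We prove that it is necessary:

\begin{thm}\label{mainthm}
  The fundamental class of an aspherical manifold~$M$ is
  representable by a product if and only if $\pi_1(M)$ is reducible.
\end{thm}

No curvature assumption is made, and the centre of~$\pi_1(M)$ is not
assumed to be finitely generated. As in~\cite{loeh,kl}, we start from
the commuting subgroups~$H_1, H_2 \subset \pi_1(M)$ that come from the
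two factors. The new point is that a map of non-zero degree is
surjective on second homology. This forces the central
extension~$H_1 \times H_2 \to H_1 H_2$ to split virtually, which
allows us to distribute the intersection~$H_1 \cap H_2$ among two
direct factors.

Sections~\ref{asphsubsec} and~\ref{esssubsec} contain a sharper and a
more general form of Theorem~\ref{mainthm}. In
Section~\ref{scsubsec}, we turn to manifolds for which the fundamental
group gives no obstruction at all.

\subsection{Representability -- aspherical manifolds}\label{asphsubsec}

In the aspherical case, the number and the dimensions of the factors
can be read off from the fundamental group.

\begin{thm}\label{asphthm}
  Let $M$ be an aspherical manifold of
  dimension~$n = n_1 + \dots + n_r$, where all~$n_i > 0$. The
  following are equivalent:
  \begin{enumerate}
  \item There is a map~$f \colon S_1 \times \dots \times S_r \to M$ of
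    non-zero degree, where $S_i$ is a manifold of dimension~$n_i$.
  \item Some subgroup~$G$ of finite index in~$\pi_1(M)$ is a direct
    product~$G_1 \times \dots \times G_r$, where $G_i$ is an
    orientable Poincar\'e duality group of dimension~$n_i$.
  \end{enumerate}
  Moreover, given~$f$, one can choose $G$, its decomposition, and
  finite coverings~$S_i' \to S_i$ such that $f$ lifts to a
  map~$f' \colon S_1' \times \dots \times S_r' \to BG$, and such that
  $f'$ is homotopic to a product of maps~$S_i' \to BG_i$ if $G$ has
  trivial centre.
\end{thm}

Recall that the \emph{surface semi-norm} of a
class~$\alpha \in H_{2r}(X;\R)$ is
\[ |\alpha|_S := \inf \Bigl\{ \sum_j |a_j| \cdot |\chi(P_j)|
   \Bigm| \alpha = \sum_j a_j \cdot (f_j)_* [P_j] \Bigr\} \in [0,\infty],
\]
where the sums are finite, $a_j \in \R$, and the~$f_j \colon P_j \to X$
are maps from products of $r$~surfaces~\cite{gromov,cl}. Its
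finiteness on certain products was studied by
Neofytidis~\cite{neosn}. For aspherical manifolds we obtain the
complete answer:

\begin{cor}\label{surfcor}
  Let $M$ be an aspherical manifold of dimension~$2r > 0$. If a finite
  covering of~$M$ is homotopy equivalent to a product of surfaces,
  then~$|[M]|_S = |\chi(M)|$. Otherwise, $|[M]|_S = \infty$.
\end{cor}

We do not claim that a finite covering of the manifold in
Theorem~\ref{asphthm} is homeomorphic to a product. Whether a
splitting of the fundamental group of an aspherical manifold comes
from a splitting of the manifold is a separate problem; L\"uck solved
it assuming the Farrell--Jones conjectures and restrictions on the
dimensions~\cite[Theorem~6.1]{lueck}.

\subsection{Irrepresentability -- rationally essential manifolds}\label{esssubsec}

An $n$-manifold~$M$ is \emph{rationally essential} if its fundamental
class has non-zero image in~$H_n(\pi_1(M))$. Up to central torsion,
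the obstruction of Theorem~\ref{mainthm} persists in this generality.

\begin{thm}\label{essthm}
  Let $M$ be a rationally essential manifold whose fundamental class
  is representable by a product. Then there are a subgroup~$\Gamma'$
  of finite index in~$\pi_1(M)$ and a central torsion
  subgroup~$T \subset \Gamma'$ such that $\Gamma'/T$ is a direct
  product of two infinite groups. In particular, if $\pi_1(M)$ is
  virtually torsion-free, then it is reducible.
\end{thm}

\subsection{Irrepresentability -- simply connected manifolds}\label{scsubsec}

Kotschick and L\"oh raised the question whether the fundamental class
of every manifold with finite fundamental group is representable by a
product~\cite{kl}. This is true in dimensions two to
five~\cite{kl,neobranched}. We show that it is false in general.

\begin{defi}[\cite{cl}]
  A manifold~$M$ is \emph{strongly inflexible} if, for each
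  manifold~$N$ of the same dimension, only finitely many integers
  occur as degrees of maps~$N \to M$.
\end{defi}

\begin{thm}\label{scthm}
  For every~$n \geq 143$, there is a simply connected smooth
  $n$-manifold that is strongly inflexible and whose fundamental class
  is not representable by a product.
\end{thm}

We make no claim that the bound~$143$ is optimal. Gromov asked whether
functorial semi-norms are trivial on simply connected
spaces~\cite[5.35]{gromov}. Crowley and L\"oh answered this for
semi-norms that may take the value~$\infty$, and left open both the
case of finite semi-norms and the case of the surface
semi-norm~\cite{cl}; see also~\cite{cmv}.

\begin{cor}\label{sccor}
  In every degree~$n \geq 143$, there is a finite functorial semi-norm
  that is non-zero on the fundamental class of a simply connected
  manifold. In every even degree~$n \geq 144$, the surface semi-norm
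  is infinite on the fundamental class of a simply connected manifold.
\end{cor}

The examples come from an explicit Sullivan algebra, which uses two
known ideas. Arkowitz and Lupton restricted self-maps by a
differential that identifies a polynomial with a Massey-type class of
different weight~\cite{al}. Gabber used the Jacobian ring
of~$x^5 + y^5 + x^2y^2$ to make a nilpotent element invisible to
derivations without killing it~\cite[Section~2]{ms}. Moreover, the
infinitesimal rigidity behind strong inflexibility
(part~\ref{rigiditem} of Section~\ref{sullivansubsec}) was found, in
the language of free loop spaces, in one of the Arkowitz--Lupton
algebras by Kuribayashi, Naito, Wakatsuki, and
Yamaguchi~\cite{knwy}. To exclude all products, we add a further
argument: the K\"unneth components of a certain class of degree~$2$
are shown to satisfy a second-order differential equation.

\subsection*{Organisation}

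Section~\ref{derivesec} deduces Theorem~\ref{mainthm} and the two
corollaries from the other theorems. Section~\ref{groupsec} contains
the proofs of Theorems~\ref{asphthm} and~\ref{essthm}.
Section~\ref{scsec}, which is independent of Section~\ref{groupsec},
contains the proof of Theorem~\ref{scthm}.

\section{Deriving Theorem~\ref{mainthm} and the corollaries}\label{derivesec}

\subsection{Poincar\'e duality groups}

We need two standard facts.

\begin{rem}\label{pdrem}\hfil
  \begin{itemize}
  \item If a direct product of finitely many groups is an orientable
    Poincar\'e duality group, then so is each factor, and the
    dimensions add up~\cite{bieri,lueck}. Such a group is infinite if
    and only if its dimension is positive.
  \item Every orientable Poincar\'e duality group of dimension~$2$ is
    the fundamental group of a surface of positive
    genus~\cite{em,el}.
  \end{itemize}
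\end{rem}

\begin{proof}[Proof (of Theorem~\ref{mainthm})]
  By Remark~\ref{pdrem}, the group~$\pi_1(M)$ is reducible if and only
  if the second condition of Theorem~\ref{asphthm} holds with~$r = 2$
  for some~$n_1, n_2 > 0$.
\end{proof}

The result of~\cite{loeh} is a special case: a torsion-free reducible
group contains~$\Z^2$, while by Preissmann's theorem the fundamental
group of a negatively curved manifold does not.

\subsection{Functorial semi-norms}

Observe that if $[M] = \sum_j a_j \cdot (f_j)_*[P_j]$, then
$\sum_j a_j \deg f_j = 1$, and so some~$f_j$ has non-zero degree.

\begin{proof}[Proof (of Corollary~\ref{surfcor})]
  If $|[M]|_S$ is finite, then $[M]$ is represented by a product of
  $r$~surfaces. By Theorem~\ref{asphthm} and Remark~\ref{pdrem}, a
  finite covering of~$M$ is homotopy equivalent to a product of
  surfaces. Conversely, such a covering shows
  that~$|[M]|_S \leq |\chi(M)|$.

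  For the reverse inequality, it suffices to
  prove~$|\chi(P)| \geq |\deg f| \cdot |\chi(M)|$ for every
  map~$f \colon P \to M$ from a product of surfaces. We may assume
  that the right hand side is non-zero. Then the groups~$G_i$ that
  Theorem~\ref{asphthm} associates with~$f$ are surface groups of
  genus at least~$2$. Hence $G$ has trivial centre, and $f'$ is
  homotopic to a product of maps of non-zero degree between surfaces.
  Kneser's inequality for each factor gives the desired estimate
  for~$f'$. The estimate for~$f$ follows, because degrees and Euler
  characteristics are multiplicative under finite coverings.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{sccor})]
  Crowley and L\"oh proved that, for~$n \geq 4$, a simply connected
  strongly inflexible $n$-manifold exists if and only if some finite
  functorial semi-norm in degree~$n$ is non-zero on a class of a simply
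  connected space, and that real classes of such spaces are linear
  combinations of images of fundamental classes of simply connected
  manifolds~\cite[Sections~1 and~3]{cl}. Together with
  Theorem~\ref{scthm}, this gives the first claim. The second follows
  from Theorem~\ref{scthm} and the observation above.
\end{proof}

\section{Proof of Theorems~\ref{asphthm} and~\ref{essthm}}\label{groupsec}

\noindent
We first derive a virtual splitting from an arbitrary map of non-zero
degree defined on a product (Section~\ref{pi1subsec}). Asphericity and
essentialness enter only afterwards, to control the size of the
factors (Section~\ref{completesubsec}).

\subsection{Notation}

Let $f \colon S = S_1 \times \dots \times S_r \to M$ be a map of
non-zero degree, where $n_i := \dim S_i > 0$ and~$n := \dim M$. The
image of~$\pi_1(f)$ has finite index. Both asphericity and rational
essentialness pass to finite coverings, so we may assume that
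$\pi_1(f)$ is surjective. We write:
\begin{itemize}
\item $\Gamma := \pi_1(M)$, and $H_i \subset \Gamma$ for the image
  of~$\pi_1(S_i)$. These subgroups are finitely generated, commute
  pairwise, and generate~$\Gamma$.
\item $P := H_1 \times \dots \times H_r$, and $N$ for the kernel of
  the multiplication map~$P \to \Gamma$.
\item $N_i \subset H_i$ for the projection of~$N$, and
  $Z := N_1 \cdots N_r \subset \Gamma$. An element of~$N_i$ lies both
  in~$H_i$ and in the product of the other~$H_j$. Hence $Z$ is central
  in~$\Gamma$ and $N$ is central in~$P$.
\item $T$ for the torsion subgroup of~$Z$. We put
  $\bar\Gamma := \Gamma/T$, and denote the images of $H_i$, $N_i$, $Z$
  in~$\bar\Gamma$ by $\bar H_i$, $L_i$, $L$. Finally, $\bar N$ is the
  kernel of~$\bar P := \bar H_1 \times \dots \times \bar H_r \to \bar\Gamma$.
\end{itemize}
As $T$ is an Abelian torsion group, $H_*(\Gamma) \to H_*(\bar\Gamma)$
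is an isomorphism.

\subsection{Splitting on the level of fundamental groups}\label{pi1subsec}

\begin{enumerate}
\item\label{injitem}
  \emph{The group~$L$ is free Abelian of finite rank, $\bar N$ lies
    in~$L_1 \times \dots \times L_r$, and $\bar N \to H_1(\bar P)$ is
    injective.}
  \begin{proof}
    The map~$H_2(S) \to H_2(M)$ is surjective because $\deg f \neq 0$,
    and $H_2(M) \to H_2(\Gamma)$ is surjective by Hopf's theorem. The
    composite factors through~$H_2(P)$. In the exact sequence
    \[ H_2(P) \longrightarrow H_2(\Gamma) \longrightarrow N \otimes \Q
       \longrightarrow H_1(P)
    \]
    of the central extension~$P \to \Gamma$, the last map is therefore
    injective. Thus $N$ modulo torsion embeds into~$H_1(P;\Z)$ modulo
    torsion, and so is finitely generated. Since $Z$ is a quotient
    of~$N^r$, the torsion-free group~$L = Z/T$ is finitely generated.

    Suppose that $h_i \in H_i$ and $h_1 \cdots h_r \in T$. Write this
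    product as~$z_1 \cdots z_r$ with~$z_i \in N_i$. Then
    $(h_i z_i^{-1})_i \in N$, so~$h_i \in N_i$. This proves
    $\bar N \subset \prod_i L_i$; in particular, $\bar N$ is central
    and torsion-free. Finally, $H_2(\bar P) \to H_2(\bar\Gamma)$ is
    surjective as well, and the exact sequence for~$\bar P \to
    \bar\Gamma$ gives the last claim.
  \end{proof}

\item\label{splititem}
  \emph{There is a subgroup of finite index
    \[ G = A_1 \times \dots \times A_r \times F \subset \bar\Gamma \]
    and a central subgroup~$K \subset A_1 \times \dots \times A_r$ with
    the following properties: $K$ and~$F$ are free Abelian of finite
    rank, $K$ has trivial image in~$H_1(G)$, and $\bar H_i$ has a
    subgroup of finite index of the form~$A_i \times F_i'$
    with~$F_i' \subset K \times F$.}
  \begin{proof}
    Let $K_i$ be the kernel of~$L_i \to H_1(\bar H_i)$, and
    write~$L_i = K_i \times F_i$. As $F_i$ injects
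    into~$H_1(\bar H_i)$ and $\bar H_i$ is finitely generated, there
    is a homomorphism from~$\bar H_i$ to a free Abelian group that
    maps~$F_i$ isomorphically onto a subgroup of finite index. Let
    $A_i$ be its kernel. Then $A_i \cap L_i = K_i$, and
    $A_i \times F_i$ has finite index in~$\bar H_i$.

    By part~\ref{injitem}, the group~$\bar N \cap \prod_i A_i$ lies
    in~$\prod_i K_i$ and injects into~$H_1(\bar P)$; so it is trivial.
    Thus $A := A_1 \cdots A_r \subset \bar\Gamma$ is the direct
    product of the~$A_i$. Put~$K := K_1 \cdots K_r$. We
    have~$A \cap L = K$: if $a_1 \cdots a_r = l_1 \cdots l_r$ with
    $a_i \in A_i$ and~$l_i \in L_i$, then $(a_i l_i^{-1})_i \in \bar N$,
    whence $a_i \in A_i \cap L_i = K_i$.

    Choose $F \subset L$ such that $K \cap F = 1$ and $KF$ has finite
    index in~$L$. Then $G := AF = A \times F$ has finite index in~$AL$,
    which contains all~$A_i F_i$ and so has finite index
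    in~$\bar\Gamma$. Put~$F_i' := F_i \cap KF$.

    Each $z \in K$ has trivial class in~$H_1(\bar\Gamma)$. Since $z$ is
    central, the transfer maps this class to $[\bar\Gamma : G]$~times
    the class of~$z$ in~$H_1(G)$, which is therefore trivial too.
  \end{proof}

\item\label{liftitem}
  \emph{There are finite coverings $S_i' \to S_i$ and $M' \to M$, a
    lift~$f' \colon S' := \prod_i S_i' \to M'$ of~$f$, and a
    map~$c \colon M' \to BG$ such that $c \circ f'$ induces the
    homomorphism
    \[ \varphi(g_1, \dots, g_r)
       = \prod_{i=1}^r \alpha_i(g_i) \cdot \kappa_i(g_i) \cdot \beta_i(g_i),
    \]
    where $\alpha_i$, $\kappa_i$, $\beta_i$ are homomorphisms
    from~$\pi_1(S_i')$ to $A_i$, $K$, $F$, respectively. The map~$c$
    is an isomorphism on~$H^1$. If $M$ is rationally essential,
    then~$c_*[M'] \neq 0$; if $M$ is aspherical, then $T = 1$ and $c$
    is a homotopy equivalence.}
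  \begin{proof}
    Take the coverings associated with the preimages
    of~$A_i \times F_i'$ and of~$G$, and let $c$ be induced by the
    surjection~$\pi_1(M') \to G$, whose kernel is~$T$. If $M$ is
    rationally essential, then the image of~$c_*[M']$
    in~$H_n(\bar\Gamma) \cong H_n(\Gamma)$ is a non-zero multiple of
    the image of~$[M]$. If $M$ is aspherical, then $\Gamma$ is
    torsion-free.
  \end{proof}

\item\label{pontitem}
  \emph{The multiplication~$\mu \colon K \times G \to G$ makes~$H_*(G)$
    a module over the exterior algebra~$H_*(K) = \Lambda(K \otimes \Q)$.
    For $z \in K$, $a \in H^1(G)$, and $\gamma \in H_k(G)$, we have
    $a \cap (z \cdot \gamma) = \pm z \cdot (a \cap \gamma)$.}
  \begin{proof}
    The module structure is
    $w \cdot \gamma := \mu_*(w \times \gamma)$. By
    part~\ref{splititem}, the class~$a$ vanishes on~$K$, so
    $\mu^* a = 1 \times a$. The formula follows from naturality of the
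    cap product.
  \end{proof}
\end{enumerate}

\subsection{Completing the proofs}\label{completesubsec}

\begin{proof}[Proof (of Theorem~\ref{asphthm})]
  That the second condition implies the first is the argument
  of~\cite[Theorem~A]{neo}: by Thom's theorem there are
  $n_i$-manifolds~$S_i$ and maps~$S_i \to BG_i$ of non-zero degree, and
  we compose their product with the finite covering~$BG \to M$.

  Conversely, let $f$ be given. By part~\ref{liftitem}, we may
  identify $M'$ with~$BG$. Every class in~$H_{n-1}(G)$ has the
  form~$a \cap [M']$ with~$a \in H^1(G)$, and $H_{n+1}(G) = 0$. So for
  all~$z \in K$, part~\ref{pontitem} gives
  \[ z \cdot (a \cap [M']) = \pm a \cap (z \cdot [M']) = 0. \]
  Hence $H_l(K) \cdot H_{n-l}(G) = 0$ for all~$l \geq 1$. Now
  $\varphi = \mu \circ (\kappa, \varphi_0)$, where
  $\kappa := \prod_i \kappa_i$ and
  $\varphi_0 := \prod_i \alpha_i \beta_i$. Thus only the K\"unneth
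  component in~$H_0(K) \otimes H_n(G)$ contributes to the degree, and
  the map~$S' \to BG$ induced by~$\varphi_0$ has the same non-zero
  degree as~$f'$.

  By Remark~\ref{pdrem}, the~$A_i$ are orientable Poincar\'e duality
  groups. Let $\vol_i$ generate the top cohomology of~$A_i$, choose an
  isomorphism~$F \cong \Z^k$, and let $x_1, \dots, x_k$ be the
  corresponding basis of~$H^1(F)$. Then $H^n(G)$ is generated by
  $\vol_1 \cdots \vol_r \cdot x_1 \cdots x_k$, and therefore
  \[ \prod_{i=1}^r \alpha_i^* \vol_i \cdot
     \prod_{j=1}^k \bigl(\beta_1^* x_j + \dots + \beta_r^* x_j\bigr)
     \neq 0 \quad\text{in $H^n(S')$}.
  \]
  On expanding, we find a partition
  $\{1,\dots,k\} = J_1 \sqcup \dots \sqcup J_r$, with empty parts
  allowed, such that all the classes
  $\alpha_i^* \vol_i \cdot \prod_{j \in J_i} \beta_i^* x_j \in H^*(S_i')$
  are non-zero. The $i$-th class has degree at most~$n_i$, and the
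  degrees add up to~$n$; so it has degree~$n_i$. Hence
  $G_i := A_i \times \Z^{J_i}$ is an orientable Poincar\'e duality
  group of dimension~$n_i$, and $G = G_1 \times \dots \times G_r$.

  If $G$ has trivial centre, then $K = F = 1$. In this case
  $G_i = A_i$ and $\varphi = \alpha_1 \times \dots \times \alpha_r$,
  which proves the last assertion.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{essthm})]
  We take~$r = 2$ and show that $G = A_1 \times A_2 \times F$ is a
  product of two infinite groups. \emph{Assume} that it is not. If
  $F \neq 1$, then $A_1 \times A_2$ is finite and~$F \cong \Z$. As
  $n \geq 2$, this gives~$H_n(G) = 0$, contrary to
  part~\ref{liftitem}. So $F = 1$ and, say, $A_1$ is finite.

  After passing to a further finite covering of~$S_1'$, we may assume
  that $\alpha_1$ is trivial. Then $c \circ f'$ is homotopic to
  $B\mu \circ (h_1 \times h_2)$ for certain maps $h_1 \colon S_1' \to BK$
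  and~$h_2 \colon S_2' \to BG$. Put $w := (h_1)_*[S_1']$
  and~$b := (h_2)_*[S_2']$. By part~\ref{liftitem},
  \[ \gamma := (c \circ f')_*[S'] = w \cdot b \neq 0. \]
  Let $z_1, \dots, z_k$ be a basis of~$K$, let $x_1, \dots, x_k$ be the
  dual basis of~$H^1(K)$, and let $y_j \in H^1(S')$ be the pull-back
  of~$h_1^* x_j$. By Poincar\'e duality in~$M'$ and
  part~\ref{liftitem}, there are~$a_j \in H^1(G)$ with
  $f'_*(y_j \cap [S']) = c^* a_j \cap f'_*[S']$. Applying~$c_*$ yields
  \[ (x_j \cap w) \cdot b = \pm\, a_j \cap \gamma. \]
  Euler's identity in the exterior algebra~$H_*(K)$ reads
  $n_1 w = \pm\sum_j z_j \cdot (x_j \cap w)$. Since $n_1 > 0$, after
  rescaling the~$a_j$ we obtain
  \[ \gamma = \sum_{j=1}^k z_j \cdot (a_j \cap \gamma). \]
  Iterate this equation $k+1$~times. By part~\ref{pontitem}, every
  resulting term is a multiple of a product of $k+1$ of the~$z_j$, and
  so is zero. This contradicts~$\gamma \neq 0$.

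  We can therefore take for~$\Gamma'$ the preimage of~$G$. The last
  assertion follows by applying the first to a finite covering of~$M$
  with torsion-free fundamental group.
\end{proof}

\section{Proof of Theorem~\ref{scthm}}\label{scsec}

\noindent
We define a Sullivan algebra with a cocycle~$\omega$ of degree~$n$
(Section~\ref{algsubsec}). We show that $\omega$ is not exact, although
every morphism to a tensor product kills its mixed K\"unneth components
(Section~\ref{sullivansubsec}). Finally, we realise~$\omega$ by a
manifold (Section~\ref{realisesubsec}).

\subsection{Notation}\label{algsubsec}

A \emph{cdga} is a non-negatively graded commutative differential
algebra over~$\Q$. Given a morphism~$\psi \colon A \to C$ of cdgas, a
\emph{derivation along~$\psi$} is a linear map~$D \colon A \to C$ of
even degree that commutes with the differentials and satisfies
$D(ab) = D(a)\psi(b) + \psi(a)D(b)$. We use the following standard
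facts~\cite[Sections~12, 14, and~17]{fht} on a finitely generated
Sullivan algebra~$A$ with generators of degree at least~$2$, ordered so
that the differential of each generator involves only earlier ones.
\begin{itemize}
\item[(R1)] There are a simply connected CW-complex~$X$ and a
  quasi-isomorphism from~$A$ to the polynomial forms~$\APL(X)$.
\item[(R2)] Morphisms defined on~$A$ lift along quasi-isomorphisms up
  to homotopy. Homotopic morphisms agree in cohomology.
\item[(R3)] Within the homotopy class of a morphism, one can add any
  coboundary to the image of a given generator while keeping the
  images of all earlier generators. (This is the homotopy extension
  property.)
\end{itemize}

Let $A_0$ be the Sullivan algebra with the following generators:
\begin{itemize}
\item The \emph{closed generators}, with differential zero, are $t$,
  $x_1, \dots, x_7$, $y_1, \dots, y_7$ of degree~$2$ and
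  $u_1, u_2, u_3$ of degree~$5$. We put
  \[ F_i := x_i^5 + y_i^5 + t\, x_i^2 y_i^2 \quad (1 \leq i \leq 7),
     \qquad g_j := F_j F_{j+1} \quad (1 \leq j \leq 4),
  \]
  with the convention~$g_4 = F_4 F_1$.
\item The \emph{remaining generators} are $\xi_i$, $\eta_i$ of
  degree~$7$, $\zeta_k$ of degree~$9$, and $e_j$ of degree~$19$, where
  $1 \leq i \leq 7$, $1 \leq k \leq 3$, $1 \leq j \leq 4$, and
  \[ d\xi_i = \frac{\partial F_i}{\partial x_i}, \quad
     d\eta_i = \frac{\partial F_i}{\partial y_i}, \quad
     d\zeta_k = F_{4+k} - u_{k+1} u_{k+2}, \quad
     de_j = g_j.
  \]
  The indices of the~$u_k$ are read modulo~$3$.
\end{itemize}
Since $g_1 g_3 = g_2 g_4$, the elements
\[ v := u_1 u_2 u_3 \qquad\text{and}\qquad \sigma := g_3 e_1 - g_4 e_2 \]
are cocycles, of degrees $15$ and~$39$. We adjoin one more
generator~$z$, of degree~$38$:
\[ A := A_0 \otimes \Lambda(z), \qquad dz = \sigma - t^{12} v. \]
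Let the \emph{weight} of a closed generator be its degree, and let the
weight of each other generator of~$A_0$ be its degree plus~$1$. The
differential of~$A_0$ preserves weights. Notice that $\sigma$ has
weight~$40$, whereas $t^{12} v$ has weight~$39$.

Fix~$n \geq 143$. There is an~$m \geq 57$ with $n = 2m + 15$
or~$n = 2m + 30$. We put
\[ (\mathcal A, \omega) :=
   \begin{cases}
     (A,\ t^m v) & \text{if $n = 2m+15$,}\\
     (A \otimes_{\Q[t]} A,\ t^m v v') & \text{if $n = 2m+30$,}
   \end{cases}
\]
where $v'$ denotes the copy of~$v$ in the second factor.

\subsection{Rigidity on the level of Sullivan algebras}\label{sullivansubsec}

\begin{enumerate}
\item\label{nonzeroitem}
  \emph{The cocycle~$\omega$ is not exact.}
  \begin{proof}
    We set~$t = 1$, keeping only the grading modulo~$2$, and construct
    a linear functional on~$A/(t-1)$ that vanishes on coboundaries and
    is non-zero on~$v$. This functional, or its tensor square, then
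    detects~$\omega$.

    Let $F := x^5 + y^5 + x^2y^2$. Define a linear
    map~$\nu \colon \Q[x,y] \to \Q$ by $\nu(x^5) = \nu(y^5) = -2$,
    $\nu(x^2y^2) = 5$, and $\nu = 0$ on all other monomials. Then
    \begin{equation}\label{nueq}
      \nu(hF) = h(0), \qquad
      \nu(h \cdot \partial F/\partial x) = \nu(h \cdot \partial F/\partial y) = 0
    \end{equation}
    for all~$h \in \Q[x,y]$. Indeed, among monomials~$h$ only $1$, $x$,
    $y$, respectively, can contribute, and $\nu(F) = 1$, while
    $\nu(5x^5 + 2x^2y^2) = \nu(5y^5 + 2x^2y^2) = 0$.

    Consider the $\Z/2$-graded differential algebra
    \[ C := \Q[b_1, \dots, b_4]/(b_1^2, \dots, b_4^2)
            \otimes \Lambda(u_1,u_2,u_3,e_1,\dots,e_4,z)
    \]
    in which the~$b_j$ and~$u_k$ are closed, $de_1, \dots, de_4$ equal
    $b_1b_2$, $b_2b_3$, $b_3b_4$, $b_4b_1$, and
    $dz = b_3b_4e_1 - b_4b_1e_2 - v$. Put
    $b_{4+k} := u_{k+1}u_{k+2}$, so that $b_i^2 = 0$ for
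    all~$i \leq 7$. Let $\rho \colon A/(t-1) \to C$ be the linear map
    that vanishes on the ideal generated by all $\xi_i$, $\eta_i$,
    $\zeta_k$ and satisfies
    \[ \rho\Bigl(\prod_{i=1}^7 h_i(x_i,y_i) \cdot p\Bigr)
       = \prod_{i=1}^7 \bigl(h_i(0) + \nu(h_i)\, b_i\bigr) \cdot p
    \]
    for polynomials~$h_i$ and monomials~$p$ in $u_k$, $e_j$,~$z$. By
    \eqref{nueq} and~$b_i^2 = 0$, we have
    $\rho(F_i a) = b_i \rho(a)$ for all~$a$, and $\rho$ vanishes on all
    multiples of $d\xi_i$, $d\eta_i$, $d\zeta_k$. Hence $\rho$ is a
    chain map, and~$\rho(v) = v$.

    Let $\lambda \colon C \to \Q$ take the value~$1$ on the monomials
    $v$, $b_3b_4e_1$, $b_1b_2e_3$ and the value~$0$ on the other
    members of the monomial basis. The only monomials whose
    differentials involve one of these three are $z$ and~$e_1e_3$. We
    have $\lambda(dz) = 0$, and $d(e_1e_3) = b_1b_2e_3 - b_3b_4e_1$ is
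    killed by~$\lambda$ as well. So $\lambda \circ \rho$ is the required
    functional.
  \end{proof}

\item\label{deritem}
  \emph{Let $\partial$ be a derivation of degree~$0$ along a
    morphism~$\psi \colon A_0 \to C$ of cdgas. Then, in~$H^*(C)$,
    \[ 2\,[\psi t]\,[\partial v] = 15\,[\partial t]\,[\psi v]
       \qquad\text{and}\qquad
       2\,[\psi t]\,[\partial \sigma] = 40\,[\partial t]\,[\psi \sigma].
    \]}
  \begin{proof}
    Let $W \colon A_0 \to A_0$ multiply each element that is homogeneous
    for the weight by its weight. Then
    $D := 2\,\psi(t) \cdot \partial - \partial(t) \cdot (\psi \circ W)$
    is a derivation along~$\psi$ with~$Dt = 0$. We have to show that
    $Dv$ and~$D\sigma$ are exact. We omit~$\psi$ from the notation.

    Since $Dt = 0$, the odd elements
    $\alpha_i := \xi_i\, Dx_i + \eta_i\, Dy_i$ satisfy
    $d\alpha_i = DF_i$. Therefore
    $D(u_{k+1}u_{k+2}) = d(\alpha_{4+k} - D\zeta_k)$, and so
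    \[ 2\,Dv = \sum_{k=1}^3 u_k \cdot D(u_{k+1}u_{k+2}) \]
    is exact.

    Next, put $\beta_j := F_j \alpha_{j+1} + F_{j+1} \alpha_j$, with
    indices in~$\{1,\dots,4\}$ read modulo~$4$. Then
    $d\beta_j = Dg_j$, so $\varepsilon_j := De_j - \beta_j$ is closed.
    The Leibniz rule gives
    \begin{align*}
      D(g_3 e_1) &= d(\beta_3 e_1 + e_3 \varepsilon_1) + g_1\beta_3 + g_3\beta_1,\\
      D(g_4 e_2) &= d(\beta_4 e_2 + e_4 \varepsilon_2) + g_2\beta_4 + g_4\beta_2.
    \end{align*}
    Both $g_1\beta_3 + g_3\beta_1$ and $g_2\beta_4 + g_4\beta_2$ equal
    \[ F_2F_3F_4\,\alpha_1 + F_1F_3F_4\,\alpha_2
       + F_1F_2F_4\,\alpha_3 + F_1F_2F_3\,\alpha_4. \]
    Hence $D\sigma$ is exact.
  \end{proof}

\item\label{odeitem}
  \emph{Let $B_1$, $B_2$ be cdgas, and let
    $\varphi \colon A \to B := B_1 \otimes B_2$ be a morphism. Denote
    by $t_k$ and~$v_k$ the components of $[\varphi t]$
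    and~$[\varphi v]$ in~$H^k(B_1) \otimes H^*(B_2)$, and put
    \[ T := t_0 + t_1 s + t_2 s^2, \qquad
       V := \sum_{k=0}^{15} v_k s^k, \qquad
       \theta := s \frac{\partial}{\partial s}.
    \]
    Then the following identities hold in~$H^*(B)[s]$:
    \begin{gather}
      2\,T \cdot \theta V = 15\,\theta T \cdot V, \label{firsteq}\\
      T^{12}\, V \cdot \bigl(4 t_0 t_1 s + (12\, t_0 t_2 + t_1^2) s^2
                             + 4 t_1 t_2 s^3\bigr) = 0. \label{secondeq}
    \end{gather}}
  \begin{proof}
    We deform $\varphi|_{A_0}$ in a two-parameter family and apply
    part~\ref{deritem}. Write the differential of~$B$ as~$d_1 + d_2$,
    and let $Z_i \subset B_i$ be the cocycles. For
    $b = \sum_k b_k$ with~$b_k \in B_1^k \otimes B_2$, put
    $b(s) := \sum_k b_k s^k$, and use the same notation in cohomology.
    The map~$b \mapsto b(s)$ is multiplicative, and
    \begin{equation}\label{scaleeq}
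      (d_1 b)(s) = s \cdot d_1(b(s)), \qquad (d_2 b)(s) = d_2(b(s)).
    \end{equation}

    \emph{The family.} By (R3) and the K\"unneth theorem, we may assume
    that $\varphi$ maps the closed generators into the
    subalgebra~$Z_1 \otimes Z_2$. Let $a$ be one of the remaining
    generators of~$A_0$. Then $d\varphi(a) \in Z_1 \otimes Z_2$, so
    $d_1 d_2 \varphi(a) = d_1 d \varphi(a) = 0$. The kernel of~$d_1d_2$
    is $B_1 \otimes Z_2 + Z_1 \otimes B_2$. We can thus write
    \[ \varphi(a) = a' + a'' \qquad\text{with}\qquad
       d_2 a' = 0, \quad d_1 a'' = 0. \]
    Let $B^\sharp := B[s,\tau,\tau^{-1}]$, with $s$ and~$\tau$ of
    degree~$0$, equipped with the differential~$\tau d_1 + d_2$. Define
    an algebra homomorphism~$\psi \colon A_0 \to B^\sharp$ by
    $\psi(a) := \varphi(a)(s)$ on the closed generators and by
    \[ \psi(a) := \frac s\tau \cdot a'(s) + a''(s) \]
    on the remaining ones. For the latter, \eqref{scaleeq} gives
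    \[ (\tau d_1 + d_2)\,\psi(a) = (d_1 a' + d_2 a'')(s)
       = \varphi(da)(s) = \psi(da).
    \]
    So $\psi$ is a morphism of cdgas, and $\theta \circ \psi$ is a
    derivation of degree~$0$ along~$\psi$.

    \emph{Passing to cohomology.} Choose graded linear
    maps~$\pi_i \colon B_i \to H^*(B_i)$ that send each cocycle to its
    class. Extend $\pi := \pi_1 \otimes \pi_2$ linearly
    over~$\Q[s,\tau^{\pm1}]$. Then $\pi d_1 = \pi d_2 = 0$, and $\pi$
    commutes with~$\theta$ and with~$b \mapsto b(s)$. Multiplication
    by~$\tau^k$ on~$B_1^k \otimes B_2$ conjugates $d_1 + d_2$
    into~$\tau d_1 + d_2$. So by the K\"unneth theorem every class
    in~$H^*(B^\sharp)$ has a representative
    in~$(Z_1 \otimes Z_2)[s,\tau^{\pm1}]$, on which $\pi$ is
    multiplicative. Therefore $\pi$ induces a homomorphism of algebras
    $H^*(B^\sharp) \to H^*(B)[s,\tau^{\pm1}]$.

    We have $\pi\psi(t) = T$ and~$\pi\psi(v) = V$. Hence the first
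    identity of part~\ref{deritem} yields~\eqref{firsteq}.

    \emph{The second identity.} Put
    $\sigma' := \varphi(g_3)e_1' - \varphi(g_4)e_2'$, and define
    $\sigma''$ in the same way from $e_1''$ and~$e_2''$. With
    $U' := \pi(\sigma')(s)$ and $U'' := \pi(\sigma'')(s)$, we have
    \[ \pi\psi(\sigma) = \frac s\tau \cdot U' + U''. \]
    On the other hand, $\sigma' + \sigma'' = \varphi(\sigma)$ is
    cohomologous in~$B$ to~$\varphi(t^{12}v)$, because $\varphi$ is
    defined on~$z$. Thus
    \[ U := U' + U'' = T^{12}\, V. \]
    Comparing the coefficients of $\tau^{-1}$ and of~$\tau^0$ in the
    second identity of part~\ref{deritem}, we obtain
    \begin{equation}\label{ueq}
      2\,T \cdot \theta U' = (40\,\theta T - 2\,T)\, U', \qquad
      2\,T \cdot \theta U'' = 40\,\theta T \cdot U''.
    \end{equation}
    By~\eqref{firsteq}, we also have
    $2\,T \cdot \theta U = 39\,\theta T \cdot U$. Comparison with the
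    sum of the equations~\eqref{ueq} shows that
    \[ 2\,T\, U' = \theta T \cdot U. \]
    Apply the operator~$2T\theta$ to this equation. By~\eqref{ueq}, the
    left hand side becomes
    \[ (42\,\theta T - 2\,T) \cdot 2\,T\,U'
       = (42\,\theta T - 2\,T) \cdot \theta T \cdot U, \]
    and the right hand side becomes
    $\bigl(2\,T \cdot \theta^2 T + 39\,(\theta T)^2\bigr)\, U$.
    Consequently,
    \[ \bigl(2\,T \cdot \theta^2 T - 3\,(\theta T)^2
             + 2\,T \cdot \theta T\bigr)\, U = 0.
    \]
    Substituting $T = t_0 + t_1 s + t_2 s^2$ gives~\eqref{secondeq}.
  \end{proof}

\item\label{mixeditem}
  \emph{For every morphism~$\varphi \colon \mathcal A \to B_1 \otimes B_2$
    of cdgas,
    \[ [\varphi\omega] \in H^0(B_1) \otimes H^n(B_2)
                       \;+\; H^n(B_1) \otimes H^0(B_2).
    \]}
  \begin{proof}
    We apply part~\ref{odeitem} to~$\varphi|_A$ and put
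    $v_{-1} := v_{16} := 0$. The classes $t_0, t_1, t_2$ have even total
    degree and so are central. For~$0 \leq k \leq 15$, the coefficient
    of~$s^{k+1}$ in~\eqref{firsteq} gives
    \begin{equation}\label{receq}
      2(k+1)\, t_0 v_{k+1} + (2k-15)\, t_1 v_k + (2k-32)\, t_2 v_{k-1} = 0.
    \end{equation}
    In particular, $2t_0v_1 = 15t_1v_0$. Using this, we find from the
    coefficients of $s$ and~$s^2$ in~\eqref{secondeq} that
    \[ t_0^{13}\, t_1 v_0 = 0, \qquad
       12\, t_0^{13}\, t_2 v_0 + 79\, t_0^{12}\, t_1^2 v_0 = 0.
    \]
    Hence $t_0^{14}$ annihilates $t_1v_0$ and~$t_2v_0$. By
    \eqref{receq} and induction, for~$k \geq 1$ the class~$t_0^k v_k$
    lies in the $\Q[t_0,t_1,t_2]$-module generated by $t_1v_0$
    and~$t_2v_0$. It follows that
    \begin{equation}\label{lefteq}
      t_0^{29}\, t_2 v_0 = 0 \qquad\text{and}\qquad
      t_0^{29}\, v_k = 0 \quad\text{for $1 \leq k \leq 15$}.
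    \end{equation}
    Interchanging $B_1$ and~$B_2$, we likewise get
    \begin{equation}\label{righteq}
      t_2^{29}\, t_0 v_{15} = 0 \qquad\text{and}\qquad
      t_2^{29}\, v_k = 0 \quad\text{for $0 \leq k \leq 14$}.
    \end{equation}

    Because $2k - 15$ is never zero, \eqref{receq} expresses~$t_1v_k$
    as a linear combination of $t_0v_{k+1}$ and~$t_2v_{k-1}$. So
    $[\varphi(t^m v)]$ is a linear combination of
    classes~$t_0^i\, t_2^j\, v_k$ with~$i + j = m$. As $m \geq 57$, one
    of $i$ and~$j$ is at least~$29$. By \eqref{lefteq}
    and~\eqref{righteq}, all these classes vanish except possibly
    $t_0^m v_0$ and~$t_2^m v_{15}$. This proves the claim for odd~$n$.

    For even~$n$, the relations \eqref{lefteq} and~\eqref{righteq} also
    hold for the components~$v_k'$ of~$[\varphi v']$, with the same
    $t_0$ and~$t_2$. Therefore $[\varphi\omega]$ is a linear combination
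    of $t_0^m v_0 v_0'$ and~$t_2^m v_{15} v_{15}'$.
  \end{proof}

\item\label{rigiditem}
  \emph{If $\partial$ is a derivation of degree~$0$ along a
    morphism~$\mathcal A \to C$ of cdgas, then $\partial\omega$ is
    exact.}
  \begin{proof}
    We compute in~$H^*(C)$ and omit the morphism from the notation.
    There, $\sigma = t^{12}v$ and $\partial\sigma = \partial(t^{12}v)$.
    By part~\ref{deritem},
    \[ 40\, t^{12} v\, \partial t = 2t\, \partial\sigma
       = 2t\, \partial(t^{12} v) = 39\, t^{12} v\, \partial t,
    \]
    so~$t^{12} v\, \partial t = 0$. Again by part~\ref{deritem}, the
    class of~$\partial\omega$ is $\frac n2\, t^{m-1} v\, \partial t$ for
    odd~$n$ and $\frac n2\, t^{m-1} v v'\, \partial t$ for even~$n$.
    Both vanish.
  \end{proof}
\end{enumerate}

\subsection{Completing the proof}\label{realisesubsec}

\begin{proof}[Proof (of Theorem~\ref{scthm})]
  By (R1), there are a simply connected CW-complex~$X$ and a
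  quasi-isomorphism~$\mathcal A \to \APL(X)$. By
  part~\ref{nonzeroitem}, the class~$[\omega] \in H^n(X)$ is non-zero.
  Thom's theorem provides a smooth $n$-manifold~$M$ and a
  map~$g \colon M \to X$ with~$g^*[\omega] \neq 0$. Since $X$ is simply
  connected and~$n \geq 4$, surgery on embedded circles allows us to
  assume that $M$ is simply connected~\cite[Section~3]{cl}.

  \emph{Irrepresentability.} Let $f \colon S_1 \times S_2 \to M$ be a
  map, where the~$S_i$ have positive dimensions adding up to~$n$. By
  (R2), the morphism~$\mathcal A \to \APL(S_1 \times S_2)$ induced
  by~$g \circ f$ lifts up to homotopy along the quasi-isomorphism
  \[ \APL(S_1) \otimes \APL(S_2) \longrightarrow \APL(S_1 \times S_2). \]
  As $H^n(S_1) = H^n(S_2) = 0$, part~\ref{mixeditem} shows
  that~$f^* g^*[\omega] = 0$. Hence~$\deg f = 0$.

  \emph{Strong inflexibility.} Let $N$ be an $n$-manifold and
  $B := \APL(N)$. It suffices to show that
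  $\langle [\varphi\omega], [N] \rangle$ takes only finitely many values
  as $\varphi$ ranges over all morphisms~$\mathcal A \to B$. Choose a
  graded decomposition $B = H \oplus dE \oplus E$, where $H \oplus dE$
  is the space of cocycles; then $H \cong H^*(N)$ is
  finite-dimensional. Let $h \colon B \to E$ be inverse to~$d$ on~$dE$
  and zero on~$H \oplus E$. By (R3), applied to the generators
  $a_1, \dots, a_q$ of~$\mathcal A$ in order, we may assume
  that~$\varphi(a_j) \in H \oplus E$ for all~$j$. This means that
  \[ \varphi(a_j) = p_j + h\bigl(\varphi(da_j)\bigr)
     \qquad\text{with $p_j \in H^{\deg a_j}$}.
  \]
  For an arbitrary point~$p = (p_j)_j$ of the finite-dimensional
  space~$\prod_j H^{\deg a_j} \otimes \C$, this recursion defines a
  homomorphism of graded
  algebras~$\varphi_p \colon \mathcal A \to B \otimes \C$. The
  elements~$\varphi_p(a_j)$ lie in a fixed finite-dimensional space and
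  depend polynomially on~$p$. So the points~$p$ for which $\varphi_p$
  commutes with the differentials form an affine algebraic set~$Y$, and
  $p \mapsto \langle [\varphi_p\omega], [N] \rangle$ is a regular
  function on~$Y$.

  The derivative of~$\varphi_p$ in the direction of a tangent vector
  of~$Y$ is a derivation of degree~$0$ along~$\varphi_p$. By
  part~\ref{rigiditem}, the differential of our function therefore
  vanishes at every smooth point of~$Y$. Thus the function is constant
  on each of the finitely many irreducible components of~$Y$.
\end{proof}

\begin{rem}
  Let $M$ be as in Theorem~\ref{scthm}. For every smooth
  $n$-manifold~$N$, there is a map~$M \mathbin{\#} N \to M$ of degree
  one, and so the fundamental class of~$M \mathbin{\#} N$ is not
  representable by a product either. Hence every finitely presented
  group is the fundamental group of such a manifold in each
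  dimension~$n \geq 143$. In particular, without asphericity no
  condition on the fundamental group alone can guarantee
  representability.
\end{rem}

\end{document}
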